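# Counterexamples to James's conjecture in every characteristic $p\ge 7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** James's conjecture on the decomposition matrices of symmetric groups and their Hecke algebras is known to hold in characteristics $2$, $3$ and $5$. We show that it fails in every other positive characteristic. For each prime $p\ge7$ and each $e\ge4$ we give an explicit counterexample in a principal block of weight $(p+5)/2$; the first of these is Speyer's example in $\mathcal H_{24}$. We also disprove the conjecture for $e=2$ and $e=3$ in all large characteristics, and obtain counterexamples in symmetric groups of rank $O(p\log p)$.

## 1. Introduction

The decomposition numbers of the Hecke algebra $\mathcal H_n$ of $\mathfrak S_n$ depend on the characteristic $p$ of the field and on the quantum characteristic $e$. For $p=0$ they are computed by the LLT algorithm [LLT, Ari]. James [Jam] predicted that the same answer is correct whenever $n<ep$.

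Williamson [Wil2] refuted this prediction with examples of very large rank. Speyer [Spe] then found a counterexample in $\mathcal H_{24}$, with $e=4$ and $p=7$, and reported further computer examples due to Mathas. The strongest general result we know is that of Goertzen, Lacabanne, Tubbenhauer and Vaz [GLTV, §1D]: the conjecture fails for symmetric groups in every characteristic $p\ge2^{14}$, in rank $O(p\log^2p)$. They also record that Mathas has proposed a family which would give a counterexample of weight $(p+5)/2$ for every $p>5$. We prove that such a family exists, for every $e\ge4$.

**Theorem A.** *Let $p\ge7$ be prime and let $e\ge4$. Put $n=\frac{e(p+7)}2-4$, so that $n<ep$. Let $\mu=(1^n)$, and let $\lambda$ be the conjugate of*
$$\Big(\tfrac{e(p+1)}2-4,\ 2e-3,\ e,\ 2,\ 1\Big).$$
*Then $d^p_{\lambda,\mu}>d^0_{\lambda,\mu}$. For $e=4$ we have $\lambda=(5,4,3^2,2,1^{2p-7})$, and $d^p_{\lambda,\mu}(v)$ has non-zero constant term, whereas $d^0_{\lambda,\mu}(v)$ does not.*

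The conjecture is true in weight at most $4$ [Ric, Fay1, Fay2], so we obtain the following.

**Corollary.** *For symmetric groups, and for Hecke algebras with any given $e\ge4$, James's conjecture holds in characteristic $p$ if and only if $p\le5$.*

The proof of Theorem A finds, in one weight space of $D^\lambda$, a root lattice of type $A_{N-1}$ with $N=1^2+2^2+\dots+k^2$. The factor $2k+1$ of $N$ supplies the prime. The only computer calculation used is Speyer's, that one $19\times19$ Gram matrix has rank $13$.

Speyer asks what happens for $e=2$ and $e=3$. Our second theorem, proved geometrically, covers these cases and gives much smaller ranks for large $p$.

**Theorem B.** *There is a constant $C$ such that the following hold for all sufficiently large primes $p$.*

1. *For every $e\ge2$, James's conjecture fails in some rank $n\le Ce\log^2p$.*
2. *For every $e\ge C\log p$, it fails in a block of weight at most $C\log p$ and rank $n\le Ce\log p$.*

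In particular it fails in a symmetric group of rank $O(p\log p)$. This bound is suggested, for an unbounded sequence of primes, in [GLTV, Remark 1D.3]. Part 2 uses the Schubert torsion of that paper, and the gain comes from a more economical passage to partitions.

## 2. Background

### 2.1. Hecke algebras, KLR algebras and adjustment matrices

We follow the conventions of [Spe], and consider only those pairs $(e,p)$ which occur, so that $p\nmid e$ or $p=e$. Thus $S^\lambda$ is the row Specht module of [KMR], $D^\mu$ is its head for $e$-restricted $\mu$, and $d^p_{\lambda,\mu}(v)=[S^\lambda:D^\mu]_v$. The adjustment matrix is defined by $D_p(v)=D_0(v)A_v$. James's conjecture says that $A_v$ is the identity if $n<ep$. The blockwise version asserts this for all blocks of weight less than $p$, so our examples refute both versions.

Let $R_\beta$ be the KLR algebra of type $A^{(1)}_{e-1}$, with generators $e(\mathbf j),y_r,\psi_r$ and the anti-involution $*$ fixing them. It is defined over $\mathbb Z$. For $e>2$, the double crossing of strands with residues $j$ and $j+1$ equals the dot on the $(j+1)$-strand minus the dot on the $j$-strand, up to one global sign. The blocks of $\mathcal H_n$ are the quotients $R_\beta^{\Lambda_0}$ [BK1].

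We call $\mathbf j$ a *word* of a module $M$ if $e(\mathbf j)M\ne0$. The character of $M$ records the dimensions of these spaces. Over any field, the simple modules are absolutely simple, have self-dual gradings, and have linearly independent characters. An induced module $M\circ M'$ has a basis indexed by shuffles [KL].

Call a simple module over $\mathbb Q$ *$p$-reducible* if its reduction modulo $p$ is not simple. The matrix $A_v$ records the composition factors of these reductions [BK2]. So we must find $p$-reducible simple modules in level one.

### 2.2. Specht modules

The module $S^\nu$ has a basis $v^T=\psi_{w^T}v^{T^\nu}$ indexed by standard tableaux. Build $T$ one node at a time. At each step, count the addable nodes minus the removable nodes which have the residue of the new node and lie above it. The total is $\operatorname{codeg}T$.

Let $\hat S^\nu$ be the shift of $S^\nu$ in which $v^T$ has degree $-\operatorname{codeg}T$. We use three standard facts [BKW, KMR, BK2].

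- **(S1)** $\hat S^\nu$ is dual to the twist of $S^{\nu'}$ by the automorphism negating residues. Hence, over $\mathbb Q$ and for $e$-regular $\nu$, its socle is a self-dual simple module $E(\nu)$, the twist of $D^{\nu'}$. All its other composition factors have non-zero shifts.
- **(S2)** The vector $\psi_{r_1}\cdots\psi_{r_l}v^{T^\nu}$ is a combination of vectors $v^T$ with $\ell(w^T)<l$, plus $v^T$ if $s_{r_1}\cdots s_{r_l}$ is a reduced expression for $w^T$ with $T$ standard.
- **(S3)** The restriction of $\hat S^\nu$ to the first $n-1$ strands is filtered by Specht modules, according to the position of $n$. The shift of each is minus the contribution of that node to the codegree. The tableaux with $n$ in the first row give the top quotient.

### 2.3. Cores and runners

Let $\rho$ be an $e$-core of content $\gamma$. Since $R^{\Lambda_0}_\gamma$ is a matrix algebra, the restriction of an $R^{\Lambda_0}_{\gamma+\beta}$-module $D$ to $R_\gamma\otimes R_\beta$ has the form $S^\rho\boxtimes D_\rho$. The functor $D\mapsto D_\rho$ is exact, and the character of $(S^\nu)_\rho$ counts standard tableaux of shape $\nu/\rho$. Such truncations are used for RoCK blocks in [Evs, MNSS].

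**Lemma 2.1.** *Over any field, if $D$ is simple and $D_\rho\neq0$, then $D_\rho$ is simple and determines $D$.*

*Proof.* Take a simple submodule $M\subseteq D_\rho$. Then $D$ is a quotient of $S^\rho\circ M$. We claim that the restriction of $S^\rho\circ M$ is just $S^\rho\boxtimes M$.

Any other shuffle would give $\eta>0$ such that both $\gamma-\eta$ and $\gamma+\eta$ are contents of partitions. Their weights are non-negative and sum to $-(\eta,\eta)$. So $\eta=k\delta$ with $k>0$. But $\gamma-k\delta$ has weight $-k$, which proves the claim.

Thus $D_\rho=M$. The module $S^\rho\circ M$ is generated by its simple restriction, so $D$ is its only simple quotient. ∎

Display $\nu$ on an abacus with $e$ runners and $r$ beads. Adding an empty runner on the right gives a partition $\nu^+$, which we consider in quantum characteristic $e+1$. The next lemma is a form of runner removal [JM] valid in positive characteristic.

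**Lemma 2.2.** *If $S^\nu$ has a $p$-reducible composition factor, then so does $S^{\nu^+}$. If $r\le e+1$ and $\nu$ is in the block of $(n)$, then the trivial module has the same multiplicity in $S^\nu$ and $S^{\nu^+}$, over any field.*

*Proof.* Label the vertices of the quivers by bead moves between neighbouring runners. One move $j$ splits into two moves $j',j''$, into and out of the new runner. Let $\mathbf j^+$ be obtained from a word $\mathbf j$ by replacing each $j$ with $j'j''$, and put $f=\sum e(\mathbf j^+)$. Call a word *unordered* if some prefix contains more letters $j''$ than $j'$.

Maksimau [Mak2] proves that, over any field, $R_\beta$ is isomorphic to the quotient of $fR_{\beta^+}f$ by the elements factoring through unordered words. The isomorphism sends $e(\mathbf j)$ to $e(\mathbf j^+)$.

Let $\rho$ be the core $\varnothing^+$. On modules $D$ for which $D_\rho$ has no unordered words, $\Psi D=fD_\rho$ is an exact functor to $R_\beta$-modules. By Lemma 2.1 it sends simple modules to simple modules or zero, and distinct surviving ones to distinct ones.

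The new runner is empty in $\rho$, so $\Psi$ is defined on $S^{\nu^+}$ and its composition factors. Following the beads shows that $\Psi S^{\nu^+}$ has the character of $S^\nu$. Thus each composition factor of $S^\nu$ is $\Psi D$ for a composition factor $D$ of $S^{\nu^+}$. If $D$ stays simple modulo $p$, then so does $\Psi D$, by comparing characters. For the last assertion, $(n)^+$ has one row when $r\le e+1$. ∎

## 3. Counterexamples in every characteristic $p\ge7$

Until the proof of Theorem A, we take $e=4$ and $n\ge24$, and put
$$\sigma=(5,4,2,1),\qquad \nu_n=(n-12,5,4,2,1),\qquad \mathbf i=(0,1,\dots,n-1).$$
The nodes of $\sigma$ carry the residues they have in $\nu_n$, so its first node has residue $3$. Write $[a]=(a,a+1,a+2,a+3)$, and $[a,b,c]$ for the concatenation $[a][b][c]$.

### 3.1. A simple module in rank 12

Let $L=E(\sigma)$, over $\mathbb Q$.

**Lemma 3.1.** *There are an invariant lattice $L_{\mathbb Z}$ and an invariant symmetric $\mathbb Z$-valued form on it with the following properties.*

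1. *$e([a,b,c])L=0$ unless $(a,b,c)\equiv(3,3,0)$ or $(3,1,2)\pmod 4$.*
2. *In these two cases $e([a,b,c])L_{\mathbb Z}$ is spanned by a vector $d$, respectively $d'$, of degree $0$ and norm $1$.*
3. *$d'=\pm gd$ for an integral element $g$ of degree $0$ involving only the last eight strands.*

*Proof.* Consider a standard $\sigma$-tableau with residue sequence $[a,b,c]$. Then $a=3$, and its first four nodes form $(4)$, with codegree $0$, or $(3,1)$, with codegree $1$. Let $\tau$ be the shape of its first eight nodes. The table lists all the remaining steps. An entry $(x;k)$ is a way of adding nodes with residues $[x]$ which contributes $k$ to the codegree.

| $\tau$ | from $(4)$ to $\tau$ | from $(3,1)$ to $\tau$ | from $\tau$ to $\sigma$ |
|---|---|---|---|
| $(4,4)$ | $(2;0)$ | $(2;1)$ | $(1;0)$ |
| $(4,3,1)$ | $(2;1)$ | $(1;0),(2;2),(3;0)$ | $(0;-1),(1;1),(2;-1),(3;1)$ |
| $(3,3,2)$ | none | $(3;1)$ | $(2;0)$ |
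| $(5,1^3)$ | none | $(1;0)$ | $(3;1)$ |
| $(4,2,1^2)$ | none | $(1;1)$ | $(0;0),(2;0),(3;2)$ |

No total is negative. The total $0$ occurs exactly once for each of
$$(b,c)=(2,0),\ (2,1),\ (2,2),\ (3,2),\ (1,0),\ (3,0),\ (1,2).$$
As $L$ is self-dual, $e([a,b,c])L$ lies in degree $0$ and has dimension at most one, and it vanishes outside this list. The first five words contain two equal neighbouring letters. The nilHecke relations make such a weight space even-dimensional, hence zero. This proves (1).

Now let $\mathbf k=(3,0,1,2,1,3,0,0,2,2,1,3)$. There are four standard $\sigma$-tableaux with this residue sequence, and none of a shape strictly dominating $\sig$$\sigma$. So $e(\mathbf k)L$ is non-zero. The nilHecke algebras on strands $7,8$ and $9,10$ make it four-dimensional, and act on it as the full matrix algebra. It has a basis $b,y_7b,y_9b,y_7y_9b$ with $\deg b=-2$. The elements $y_7+y_8$, $y_9+y_{10}$ and all other dots commute with this matrix algebra, so act as zero.

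Scale the invariant form so that $\langle b,y_7y_9b\rangle=1$, and let $L_{\mathbb Z}$ be the lattice generated by $b$. The integral nilHecke algebras act as the maximal order $\mathrm{Mat}_4(\mathbb Z)$, so $e(\mathbf k)L_{\mathbb Z}$ is spanned by the displayed basis. Hence the form is integral on $L_{\mathbb Z}$.

Crossings of non-adjacent residues turn the last eight letters of $\mathbf k$ into $(3,1,0,2,0,2,1,3)$, and also into $(1,3,2,0,2,0,3,1)$. In each word, cross the second letter with the third, and the sixth with the seventh. This gives $[3][0]$ and $[1][2]$, and defines elements $h,h'$ of degree $2$. Put $d=hb$ and $d'=h'b$. The quadratic relations give
$$h^*hb=-y_7y_{10}b=y_7y_9b,\qquad h'^*h'b=-y_8y_9b=y_7y_9b.$$
So $d$ and $d'$ have norm $1$, which proves (2). For (3), take $g=h'\psi_7\psi_9h^*$. ∎

### 3.2. An induced module

Let $Z_n(z)$ be the module of rank one over $\mathbb Z[z]$ with word $(0,1,\dots,n-13)$, on which every $y_r$ acts as $z$ and every $\psi_r$ as zero. Here $\deg z=2$. Put
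$$X_n(z)=Z_n(z)\circ L_{\mathbb Z}.$$
In a shuffle, call the letters from $Z_n(z)$ *upper* and those from $L$ *lower*.

In a shuffle equal to $\mathbf i$, the number of lower letters before any upper letter is divisible by $4$. So the lower letters form three *bricks*, each of four consecutive positions. If $a_s$ upper letters precede the $s$th brick, then the lower word is $[a_1,a_2,a_3]$. By Lemma 3.1, the shuffles contributing to $e(\mathbf i)X_n(z)$ are indexed by
$$\mathcal P_n=\{(a_1,a_2,a_3):\ 0\le a_1\le a_2\le a_3\le n-12,\quad (a_1,a_2,a_3)\equiv(3,3,0)\text{ or }(3,1,2)\}.$$
We call the congruence class of a triple its *type*. Counting the two types gives
$$|\mathcal P_{4k+12}|=\binom{k+2}3+\binom{k+1}3=\frac{k(k+1)(2k+1)}6.\tag{3.1}$$

Crossing a letter with a whole brick has degree $0$. Thus $e(\mathbf i)X_n(z)$ has a $\mathbb Z[z]$-basis in degree $0$. Let $B_n$ be the degree $0$ part of the integral algebra $e(\mathbf i)Re(\mathbf i)$. It acts on this basis by integer matrices, independent of $z$. We may therefore identify the $B_n$-modules
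$$U_n=e(\mathbf i)X_n(0)=e(\mathbf i)X_n(1).$$

We compute at $z=1$, using the intertwiners of [KKK, §1.3]. These are $\varphi_r=\psi_ry_r-y_r\psi_r$ when the residues in positions $r,r+1$ agree, and $\varphi_r=\psi_r$ otherwise. They satisfy the braid relations and permute the dots.

The dots have eigenvalue $1$ on upper letters and $0$ on lower ones. So $X_n(1)$ is the direct sum, over shuffles $w$, of the generalised eigenspaces $\varphi_w(1\otimes L_{\mathbb Z})$. The action on $\varphi_w(1\otimes x)$ obeys the following *local rules*.

- A dot acts as $1$ in an upper position, and acts on $x$ in a lower position.
- If positions $r,r+1$ are both upper, then $\psi_r$ acts as zero. If both are lower, it acts on $x$.
- Otherwise $\varphi_r$ exchanges the two letters, with a factor $1$ or $\varphi_r^2$ according to the direction. We have $\psi_r=\varphi_r$ if the residues differ, and $\psi_r=(\varphi_r-1)(y_r-y_{r+1})^{-1}$ if they agree.

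For $P\in\mathcal P_n$ with shuffle $w$, let $f_P$ be $\varphi_w(1\otimes d)$ or $\varphi_w(1\otimes d')$, according to its type.

**Lemma 3.2.** *The $f_P$ form a $\mathbb Z$-basis of $U_n$. For the form making this basis orthonormal, $\langle ax,x'\rangle=\langle x,a^*x'\rangle$ for all $a\in B_n$.*

*Proof.* The first claim is clear from the above. By Frobenius reciprocity, the form on $L_{\mathbb Z}$ extends to an invariant form on $X_n(1)$, for which different eigenspaces are orthogonal.

When an upper letter passes a lower one, $\varphi_r^*\varphi_r$ is $-1$ for equal residues and $1$ for non-adjacent ones. For the two adjacent residues it is $1$ and $-1$ in some order, plus dots on lower strands. Dots kill $d$ and $d'$, so the product over a brick is $1$. ∎

A *window* $W$ is a set of eight consecutive positions. Let $\Theta_W\in B_n$ be the product of sixteen crossings exchanging its two halves. It satisfies $\Theta_W^*=\Theta_W$, and its first crossing involves the two middle positions. Call $\{P,P'\}$ a *$W$-pair* if one is obtained from the other by moving a brick from one half of $W$ to the other, past four upper letters.

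Suppose that distinct $P,P'\in\mathcal P_n$ agree outside $W$. Every brick that moves lies inside $W$ in both. A change of type moves the second and third bricks, which span at least nine positions. So the types agree, and $\{P,P'\}$ is a $W$-pair.

Hence $\Theta_W$ is block diagonal, with a $2\times2$ block for each $W$-pair and $1\times1$ blocks elsewhere. The off-diagonal entries are $\pm1$, since only the term using $\varphi_r$ at all sixteen crossings contributes to them.

We need one more element, linking $P=(3,3,4)$ with $P'=(3,5,6)$. It acts in positions $8,\dots,18$, and no other triple agrees with these two outside those positions. In this range $P$ reads: brick, upper letter, brick, two upper letters. Define $\Theta'\in B_n$ as follows.

1. Cross the first upper letter to the left of the first brick.
2. Apply $g$ to the eight lower letters.
3. Cross the second upper letter leftwards past both bricks, and the third past one brick.

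Again only the term using $\varphi_r$ at every crossing in steps 1 and 3 reaches $P'$. By Lemma 3.1, $\langle\Theta'f_P,f_{P'}\rangle=\pm1$.

We also record that
$$\text{any two consecutive positions are both upper in some }P\in\mathcal P_{24}\subseteq\mathcal P_n.\tag{3.2}$$
Indeed, $(11,11,12)$, $(3,11,12)$, $(3,3,12)$ and $(3,3,4)$ are upper in positions $1$–$11$, $8$–$15$, $12$–$20$ and $17$–$n$ respectively.

Let $\chi$ be the character by which $B_n$ acts on the trivial module $S^{(n)}$.

**Lemma 3.3.** *Suppose that $u=\sum u_Pf_P$ spans a one-dimensional $B_n$-submodule of $U_n\otimes\mathbb Q$. Then the $u_P$ are equal up to sign, and $B_n$ acts on $u$ by $\chi$.*

*Proof.* Suppose that $P,P'$ are linked by $\Theta=\Theta_W$ or $\Theta'$. The eigenvalues of $\Theta$ and $\Theta^*$ on $u$ are integers. Comparing coefficients gives $u_P\in\mathbb Zu_{P'}$ and $u_{P'}\in\mathbb Zu_P$. These links connect $\mathcal P_n$, which proves the first claim.

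The algebra $B_n$ is spanned by $e(\mathbf i)$ and elements $a$ ending on the right in some $\psi_r$. By (3.2), such an $a$ kills some $f_P$. Then $\langle a^*u,f_P\rangle=0$, so $a^*u=0$. As $a$ and $a^*$ have the same eigenvalue on $u$, also $au=0$. ∎

### 3.3. Comparison with the Specht module

We now work over $\mathbb Q$. The presentation of Specht modules in [KMR] gives a homomorphism $Z_n(0)\circ\hat S^\sigma\to\hat S^{\nu_n}$, which is injective on $1\otimes \hat S^\sigma$. It preserves degrees, since the first row contributes $+1$ and $-1$ to the codegree of each brick. Restricting it gives a non-zero map
$$\theta_n\colon X_n(0)\to\hat S^{\nu_n}.$$
Let $K_n$ be the kernel of $\theta_n$ on $U_n\otimes\mathbb Q$.

The image of $\theta_n$ contains the socle $E(\nu_n)$. Its $\mathbf i$-weight space lies in degree $0$, so only unshifted composition factors contribute to it. By (S1),
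$$(U_n\otimes\mathbb Q)/K_n\cong e(\mathbf i)E(\nu_n).\tag{3.3}$$

For $n>24$, the shuffles ending in a lower letter span a submodule of $X_n(z)$ for the first $n-1$ strands, with quotient $X_{n-1}(z)$. At $z=0$ this submodule is generated by $1\otimes L$. So $\theta_n$ maps it into the kernel of the quotient map $\hat S^{\nu_n}\to\hat S^{\nu_{n-1}}$ of (S3), and the induced map on quotients is $\theta_{n-1}$.

The resulting map $U_n\to U_{n-1}$ is independent of $z$. At $z=1$, the local rules and Schur's lemma for $L$ show that it is a non-zero multiple of the coordinate projection. In particular, the coordinate projection sends $K_n$ into $K_{n-1}$.

**Proposition 3.4.** *After changing the signs of some $f_P$, the space $K_n$ is spanned by $u_n=\sum_{P\in\mathcal P_n}f_P$, for every $n\ge24$.*

*Proof.* **Step 1: $n=24$.** We have $|\mathcal P_{24}|=14$. By (S1), $\dim e(\mathbf i)E(\nu_{24})$ is the rank of the Gram matrix in [Spe, §3], which is $13$. So $K_{24}$ is a line, and Lemma 3.3 applies to it.

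It follows that on $U_{24}$ every $1\times1$ block of every $\Theta_W$ is zero. Every $2\times2$ block is $\pm\left(\begin{smallmatrix}1&-\varsigma\\-\varsigma&1\end{smallmatrix}\right)$ for a sign $\varsigma$.

**Step 2: the operators $\Theta_W$ for all $n$.** Fix $W$ and $P\in\mathcal P_n$. If both middle positions of $W$ are upper, then $\Theta_Wf_P=0$. Otherwise $W$ contains a whole brick. It then contains at most four upper letters, taken from the two gaps next to that brick.

We claim that the same configuration occurs in a window of some element of $\mathcal P_{24}$ of the same type. Consider the numbers of upper letters before, between and after the bricks. For $n=24$ and the first type, these are $(3,0,1,0)$ with $4$ added to an entry twice. For the second type they are $(3,2,1,2)$ with $4$ added once. The claim could only fail if two neighbouring gaps of the second type both had to be enlarged. That would require at least five upper letters in $W$.

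By the local rules, the description in Step 1 therefore holds for all $n$. Moreover $\varsigma$ depends only on the type and on the index $s$ of the brick that moves. Multiply $f_P$ by $\prod_s\varsigma_s^{\lfloor a_s/4\rfloor}$ and by a sign depending on its type. In this way we arrange that every $\varsigma$ is $1$ and that $K_{24}=\mathbb Qu_{24}$.

Now $\Theta_Wu_n=0$ for all $W$. Also, $1-\frac12\Theta_W^2$ permutes the basis, by exchanging the two members of each $W$-pair.

**Step 3: $u_n\in K_n$.** Let $n>24$, and put $x=\theta_n(u_n)$. By induction, $x$ involves only tableaux in which $n$ is not in the first row.

Let $n=25$. Besides the end of the first row, the only removable $0$-node of $\nu_{25}$ is $(5,1)$, and it contributes $0$ to the codegree. So $x$ lies in degree $0$ of $\hat S^{(13,5,4,2)}$. Since $\mathcal P_{25}=\mathcal P_{24}$, the algebra $B_{24}$ acts on $x$ by $\chi$. If $x\ne0$, the trivial module would be an unshifted composition factor of $\hat S^{(13,5,4,2)}$. This contradicts (S1).

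Let $n\ge26$ and suppose that $x\ne0$. Choose $v^T$ occurring in $x$ with $\ell(w^T)$ maximal. The entries below the first row of $T$ form three bricks, with $a_1\equiv3\pmod4$ and $a_3=n-12\ge14$.

If $a_1\ge11$, choose the first brick. Otherwise $a_1\le7$; choose the second brick if $a_2\ge11$, and the third if $a_2\le10$. The chosen brick immediately follows four entries of the first row, and at least five more entries of that row precede these. Exchanging the brick with those four entries gives a standard tableau $T'$ with $\ell(w^{T'})=\ell(w^T)+16$.

Let $W$ be the window of this exchange. By (S2), the coefficient of $v^{T'}$ in $\Theta_Wx$ equals the coefficient of $v^T$ in $x$. This contradicts $\Theta_Wx=0$.

**Step 4: $\dim K_n=1$.** Write $P\sim P'$ if every element of $K_n$ has equal coordinates at $P$ and $P'$. Since $K_n$ projects into $K_{24}$, one equivalence class contains $\mathcal P_{24}$.

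Each permutation $1-\frac12\Theta_W^2$ preserves $\sim$, and fixes an element of $\mathcal P_{24}$ by (3.2). So it preserves that class. These permutations can move any triple into $\mathcal P_{24}$, so the class is all of $\mathcal P_n$. ∎

**Proof of Theorem A.** Let $e=4$ and $n=2p+10$. Then $k=(p-1)/2$ in (3.1), so
$$\langle u_n,u_n\rangle=|\mathcal P_n|=\frac{p(p^2-1)}{24}\equiv0\pmod p.$$
By (3.3) and Proposition 3.4, $U_n/\mathbb Zu_n$ is a $B_n$-lattice in $e(\mathbf i)E(\nu_n)$. The functional $\langle u_n,-\rangle$ maps this lattice onto $\mathbb F_p$. By Lemmas 3.2 and 3.3, $B_n$ acts on the quotient by $\chi$.

A graded simple module with a non-zero degree $0$ part in its $\mathbf i$-weight space is determined by that part as a $B_n$-module. Hence the reduction of $E(\nu_n)$ modulo $p$ has the trivial module as an unshifted composition factor. By (S1), the $(\lambda,\mu)$-entry of $A_v$ has non-zero constant term. This proves the theorem for $e=4$.

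For $e>4$, display $\nu_n$ with five beads and apply Lemma 2.2 a total of $e-4$ times, in characteristics $0$ and $p$. The bead positions $2p+2,8,6,3,1$ become $\frac{e(p+1)}2,2e,e+2,3,1$, giving the stated partition. ∎

**Remarks.**

1. The lattice $u_n^\perp$ is the root lattice of type $A_{N-1}$, where $N=|\mathcal P_n|$. For $n=24$ its determinant is $14$, the non-trivial elementary divisor found in [Spe]. The appearance of type $A_{13}$ is also noted in [GLTV]. As a further check, the table in Lemma 3.1 reproduces Speyer's graded dimension $9v^4+43v^2+19$.
2. We know Mathas's proposed family only through [GLTV, Remark 1D.2]. Its weights agree with ours, and we expect it to be the family above.

## 4. Counterexamples of small rank

### 4.1. From quivers to partitions

Let $Q$ be either the Kronecker quiver with sink $0$, when $e=2$, or an oriented path inside the $e$-cycle. The orientation only rescales generators of $R_\beta$ by signs. Let $G$ be the group acting on the space of complex representations of dimension $\beta$. Let $\mathcal U$ be the open set of preprojective representations, which has finitely many orbits $\mathcal O_M$.

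For a word $\mathbf j$, let $\mathcal L_{\mathbf j}$ be the pushforward of the constant sheaf from the variety of representations with a composition series of type $\mathbf j$. The equivariant Ext algebra of $\bigoplus\mathcal L_{\mathbf j}$ is $R_\beta$, with coefficients in $\mathbb Q_p$ [VV] and in $\mathbb Z_p$ [Mak1, §2]. Thus indecomposable summands correspond to indecomposable projective modules.

For $M\in\mathcal U$, write $M=\bigoplus X_a^{m_a}$, ordered so that $\operatorname{Ext}^1(X_b,X_a)=0$ for $a\le b$. List the vertices of each $X_a^{m_a}$ with multiplicity, putting targets of arrows before sources, and concatenate the lists. This gives a word $\mathbf j(M)$. A generic representation with a series of this type has subquotients $X_a^{m_a}$ and splits, so $\mathcal L_{\mathbf j(M)}$ has support $\overline{\mathcal O_M}$.

Hence $\mathrm{IC}(M)$ is a summand of $\mathcal L_{\mathbf j(M)}$ over $\mathbb Q_p$. It corresponds to a simple module $D(M)$, whose words are those $\mathbf j$ for which $\mathrm{IC}(M)$ occurs in $\mathcal L_{\mathbf j}$.

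The sheaves $\mathcal L_{\mathbf j}|_{\mathcal U}$ are parity complexes over $\mathbb Z_p$, in the sense of [JMW]. To see this, consider the torus which scales the indecomposable summands of $M$ and, in the Kronecker case, one arrow. It fixes finitely many composition series of $M$. A generic cocharacter close to the one acting by $t^a$ on $X_a^{m_a}$ contracts the slice $\operatorname{Ext}^1(M,M)$. The preimage of this slice is smooth, so the Białynicki-Birula decomposition paves the fibre over $M$ by affine spaces.

Let $\mathcal E(M)$ be the indecomposable parity sheaf on $\mathcal U$ attached to $\mathcal O_M$. The next criterion is the one used in [Wil1].

**Lemma 4.1.** *If a shift of $\mathrm{IC}(M)$ is a summand of $\mathcal E(M')\otimes\mathbb Q_p$ for some $M'\not\cong M$, then $D(M)$ is $p$-reducible.*

*Proof.* Let $\mathcal A$ be the sum of the indecomposable summands of the $\mathcal L_{\mathbf j}$ over $\mathbb Z_p$, each taken once up to shift. By Brauer reciprocity, the length of the reduction of $D(M)$ is the multiplicity of $\mathrm{IC}(M)$ in $\mathcal A\otimes\mathbb Q_p$. Both $\mathcal E(M)$ and $\mathcal E(M')$ occur in $\mathcal A|_{\mathcal U}$, so this multiplicity is at least two. ∎

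We now realise $D(M)$ in level one, using ribbon tilings in the spirit of [ADM+]. We allow a rotation of the residues.

**Lemma 4.2.** *Let $M\in\mathcal U$ and let $\rho$ be an $e$-core. Suppose that*

- (a) *$M$ has a basis indexed by the nodes of $\nu/\rho$, compatibly with residues, in which each arrow sends a node to zero or to its left or upper neighbour;*
- (b) *some standard tableau of shape $\nu/\rho$ has residue sequence $\mathbf j(M)$.*

*If $D(M)$ is $p$-reducible, then $S^\nu$ has a $p$-reducible composition factor.*

*Proof.* By (b), some composition factor $D$ of $(S^\nu)_\rho$ has the word $\mathbf j(M)$. By (a), every word of $D$ is the type of a composition series of $M$.

We claim that $D=D(M')$ for some $M'\in\mathcal U$. For a path, every simple module has this form. In the Kronecker case, subrepresentations of preprojectives are preprojective. So every non-empty prefix of a word of $D$, or of any $D(M')$, contains more $0$s than $1$s.

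The characters of simple modules with this prefix property are independent functionals on $U(\mathfrak n^+)_\beta$. Take a PBW basis in which the roots $\alpha_0+k\delta$ come last. These functionals vanish on every basis element involving any other root. So there are at most as many such modules as orbits in $\mathcal U$, which proves the claim.

Since $\mathbf j(M)$ is a word of $D(M')$, we have $M'\in\overline{\mathcal O_M}$. Since $\mathbf j(M')$ is the type of a composition series of $M$, we have $M\in\overline{\mathcal O_{M'}}$. So $D=D(M)$. By Lemma 2.1, $D=D'_\rho$ for a composition factor $D'$ of $S^\nu$. If $D'$ stayed simple modulo $p$, then so would $D$. ∎

### 4.2. The Kronecker quiver

Let $\mathbb C[x,y]_k$ be the space of forms of degree $k$. The indecomposable preprojectives are $X_k=(\mathbb C[x,y]_{k-1}\rightrightarrows\mathbb C[x,y]_k)$ for $k\ge0$.

For $M\in\mathcal U$, let $F_0,F_1$ be its two vector spaces, and define
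$$F_{l+2}=\ker\big((y,-x)\colon F_{l+1}^2\to F_l\big).$$
The two projections $F_{l+2}\to F_{l+1}$ make $F=\bigoplus F_l$ a $\mathbb C[x,y]$-module. If $M=\bigoplus X_k\otimes W_k$, then $F_l=\bigoplus_k\mathbb C[x,y]_{k-l}\otimes W_k$.

Fix dimensions, and let $Y$ be the variety of pairs $(M,N)$, where $M\in\mathcal U$ and $N\subseteq F$ is a graded submodule of those dimensions with $N_0=F_0$ and $N_1=F_1$. It is projective over $\mathcal U$. This construction is modelled on the graded quiver varieties and desingularisations of [HL, CFR].

Choose bases of the $N_l$ and build $N$ downwards from the top degree. Given the injection $N_{l+2}\to N_{l+1}^2$, a pair of commuting maps to $N_l$ is just a linear map $N_{l+1}^2/N_{l+2}\to N_l$. So we get a tower of open subsets of vector bundles. Thus $Y$ is smooth, and its tangent class is
$$\sum_{l\ge0}\big(2\operatorname{Hom}(N_{l+1},N_l)-\operatorname{Hom}(N_{l+2},N_l)\big)-\sum_{l\ge2}\operatorname{End}N_l.$$
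The torus argument of §4.1 shows that the pushforward of the constant sheaf on $Y$ is a parity complex.

Let $\Phi$ be the fibre over $M$, and put $V_l=F_l/N_l$ on $\Phi$. Substitute $N_l=F_l-V_l$ above, and use $F_l-2F_{l+1}+F_{l+2}=W_l$. The terms without $V$ have total rank $\dim G-\dim\operatorname{End}M=\dim\mathcal O_M$. So the preimage of a transverse slice at $M$ has tangent class
$$\sum_l\big(\operatorname{Hom}(W_l\oplus V_{l+1}^2,V_l)-\operatorname{End}V_l\big)+\sum_l\operatorname{Hom}(V_{l+2},W_l-V_l)\tag{4.1}$$
along $\Phi$.

Given $t_1,\dots,t_h\in\{0,1\}$, choose the following dimensions, for $1\le j\le h$.

| $l$ | $3j$ | $3j-1$ | $3j-2$ | $0$ |
|---|---|---|---|---|
| $\dim W_l$ | $7$ (but $6$ if $j=h$) | $t_j$ | $t_j+2$ | $4$ |
| $\operatorname{rank}V_l$ | $2$ | $2$ | $0$ | $0$ |

Put
$$g_0=\begin{pmatrix}9&3\\3&6\end{pmatrix},\qquad g_1=\begin{pmatrix}3&1\\1&3\end{pmatrix}.$$

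**Proposition 4.3.** *If $p$ divides the lower right entry $c$ of $g_{t_h}\cdots g_{t_1}$, then $D(M)$ is $p$-reducible.*

*Proof.* Write $A_j=V_{3j}$ and $A'_j=V_{3j-1}$. As $V_{3j+1}=0$, the space $A_j$ is an arbitrary two-dimensional quotient of $W_{3j}$, with kernel $H_j$, say. Likewise $A'_j$ is an arbitrary two-dimensional quotient of $A_j^2\oplus\mathbb C^{t_j}$. There are no other conditions.

So $\Phi$ is a tower of Grassmann bundles, and its tangent class is the first sum in (4.1). Putting $H_0=W_0$, the dual of its normal bundle has class
$$\sum_{j=1}^h\big((t_j+2)A_j+A'_j\otimes H_{j-1}^*\big).$$
This has rank $\dim\Phi$. We compute its Euler number, starting at $j=1$, by two standard rules for Schur classes $s_\kappa$.

1. Pushing $s_{(a,b)}(A'_j)$ down its Grassmann bundle gives $s_{(a-2-t_j,\,b-2-t_j)}(A_j\oplus A_j)$ [JLP].
2. For $j<h$, multiply $s_{(a,b)}(A_j)$ by the Euler class of $A'_{j+1}\otimes H_j^*$ and integrate over the choice of $A_j$. The result is $s_{(a,b)}(A'_{j+1})$ if $a\le5$, and $0$ otherwise. This follows from the dual Cauchy identity and the duality of Schubert classes.

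For a bundle $A$ of rank two, the Littlewood–Richardson rule gives
$$\begin{aligned}s_2(A\oplus A)&=3s_2+s_{11},& s_{31}(A\oplus A)&=3s_4+9s_{31}+3s_{22},\\ s_{11}(A\oplus A)&=s_2+3s_{11},& s_{22}(A\oplus A)&=s_4+3s_{31}+6s_{22}.\end{aligned}$$

Start with a class $\xi s_{53}(A_j')+\eta s_{44}(A'_j)$. Apply rule 1, multiply by $c_2(A_j)^{t_j+2}$, and apply rule 2. When $t_j=0$ the term $s_4$ becomes $s_{62}$ and is discarded. The result is a class of the same form, with $(\xi,\eta)^{\mathsf T}$ multiplied by $g_{t_j}$.

The initial class is $c_2(A_1')^4=s_{44}$. The final integration, over the quotients of $\mathbb C^6$, extracts the coefficient of $s_{44}$. So the Euler number is $\pm c$, and $c>0$.

By [JMW, §3], the multiplicity of the unshifted $\mathcal E(M)$ in the self-dual pushforward from $Y$ is the rank modulo $p$ of the $1\times1$ matrix $(\pm c)$, which is $0$. The multiplicity of the unshifted $\mathrm{IC}(M)$ over $\mathbb Q_p$ is its rank over $\mathbb Q$, which is $1$. Now apply Lemma 4.1. ∎

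Encoding matrix products as Euler numbers, and then appealing to expansion, follows [Wil2] and its appendix.

### 4.3. Proof of Theorem B

**Part 1.** The matrices $g_0^2/45$ and $g_1^2/8$ lie in $\mathrm{SL}_2(\mathbb Z[1/10])$. They are hyperbolic with no common eigenvector, so generate a Zariski dense subgroup. For large $p$ their reductions therefore generate $\mathrm{SL}_2(\mathbb F_p)$ [MVW], and the resulting Cayley graphs form a family of expanders [SV, Theorem 1].

For any subset $S$ and group element $s$ we have $|Ss\setminus S|=|Ss^{-1}\setminus S|$. So the set of positive words of a given length or less grows by a fixed factor at each step, until it exceeds half the group. Hence every element is a positive word of length $O(\log p)$. Choosing an element with lower right entry $0$, we satisfy Proposition 4.3 with $h=O(\log p)$.

Split the summands $X_k$ of $M$ into at most eleven sequences $k_1>k_2>\cdots$, each lying in a single class modulo $3$. Let $\rho$ be the staircase $2$-core with $11(3h+1)$ addable nodes. Allot to each sequence $3h+1$ consecutive rows, the first being row $r$, say.

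For each $s$ in turn, add one node to row $r+2(s-1)$ and two nodes to each of the next $k_s$ rows. These nodes form a ribbon, and represent the monomial basis of $X_{k_s}$. The ribbons of one sequence are nested, and those of different sequences do not touch.

The result is a partition $\nu$ of size $O(h^2)$ satisfying condition (a) of Lemma 4.2. Adding the ribbons in order of decreasing length gives (b). This proves Part 1 for $e=2$.

The partition $\nu$ has an abacus display with $O(h)$ beads, in positions $O(h)$. Adding $e-2$ empty runners gives a partition of size $O(eh^2)$, and Lemma 2.2 completes the proof.

**Part 2.** By [GLTV, Theorem 1C.1], there are permutations $x<w$ in $\mathfrak S_m$, with $m=O(\log p)$, having two properties. The Kazhdan–Lusztig basis element of $x$ occurs in the $p$-canonical basis element of $w$. Also, the RSK shape of $x$ has at most three rows.

Assume that $e\ge2m$. Let $Q$ be a path with $2m-1$ vertices, oriented towards its centre, and take the dimension vector $(1,2,\dots,m,\dots,2,1)$. The representations in which all maps are injective form an open set, and their isomorphism classes are those of pairs of complete flags in $\mathbb C^m$. Lemma 4.1 shows that $D(M)$ is $p$-reducible, where $M$ is a pair of flags in relative position $x$.

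The summands of $M$ are intervals containing the centre, with arms of lengths $m-i$ and $m-x(i)$, for $1\le i\le m$. There is a non-split extension of one by another only if the first is longer on both sides.

Write $x$ as a union of three increasing subsequences. Each gives strictly nested intervals, which are the diagonal hooks of a partition inside an $m\times m$ square. The $e$-core
$$\rho=\big((2e-2m)^m,(e-m)^m\big)$$
has three addable nodes, all of the same residue, and each has room for such a square. Attach the three partitions at these nodes to obtain $\nu$.

Condition (a) of Lemma 4.2 holds, and adding the hooks in order of decreasing length gives (b). Finally $|\nu|=3m(e-m)+m^2<3em$, so the weight is less than $3m$. ∎

**Remark.** Taking $h=19$ and every $t_j=1$ gives $c=2^{18}(2^{19}+1)$. This is divisible by the prime $p=174\,763$, while $|\nu|<220\,000<2p$. So this is an explicit counterexample for $e=2$.

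For $e=2$ and $e=3$, our results leave finitely many primes undecided. They also do not address Speyer's conjecture that James's conjecture holds in weight $5$.

**Question.** What is the smallest characteristic in which James's conjecture fails for $e=2$, and for $e=3$?

## References

- [ADM+] D. Abbasian, L. Difulvio, R. Muth, G. Pasternak, I. Sholtes, F. Sinclair, *Cuspidal ribbon tableaux in affine type A*, Algebr. Comb. 6 (2023).
- [Ari] S. Ariki, *On the decomposition numbers of the Hecke algebra of $G(m,1,n)$*, J. Math. Kyoto Univ. 36 (1996).
- [BK1] J. Brundan, A. Kleshchev, *Blocks of cyclotomic Hecke algebras and Khovanov–Lauda algebras*, Invent. Math. 178 (2009).
- [BK2] J. Brundan, A. Kleshchev, *Graded decomposition numbers for cyclotomic Hecke algebras*, Adv. Math. 222 (2009).
- [BKW] J. Brundan, A. Kleshchev, W. Wang, *Graded Specht modules*, J. Reine Angew. Math. 655 (2011).
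- [CFR] G. Cerulli Irelli, E. Feigin, M. Reineke, *Desingularization of quiver Grassmannians for Dynkin quivers*, Adv. Math. 245 (2013).
- [Evs] A. Evseev, *RoCK blocks, wreath products and KLR algebras*, Math. Ann. 369 (2017).
- [Fay1] M. Fayers, *Decomposition numbers for weight three blocks of symmetric groups and Iwahori–Hecke algebras*, Trans. Amer. Math. Soc. 360 (2008).
- [Fay2] M. Fayers, *James's Conjecture holds for weight four blocks of Iwahori–Hecke algebras*, J. Algebra 317 (2007).
- [GLTV] T. Goertzen, A. Lacabanne, D. Tubbenhauer, P. Vaz, *Hexagonal webs, Schubert torsion and Kazhdan–Lusztig coefficients*, arXiv:2612.26103.
- [HL] D. Hernandez, B. Leclerc, *Quantum Grothendieck rings and derived Hall algebras*, J. Reine Angew. Math. 701 (2015).
- [Jam] G. James, *The decomposition matrices of $GL_n(q)$ for $n\le10$*, Proc. London Math. Soc. 60 (1990).
- [JM] G. James, A. Mathas, *Equating decomposition numbers for different primes*, J. Algebra 258 (2002).
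- [JLP] T. Józefiak, A. Lascoux, P. Pragacz, *Classes of determinantal varieties associated with symmetric and skew-symmetric matrices*, Math. USSR-Izv. 18 (1982).
- [JMW] D. Juteau, C. Mautner, G. Williamson, *Parity sheaves*, J. Amer. Math. Soc. 27 (2014).
- [KKK] S.-J. Kang, M. Kashiwara, M. Kim, *Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras*, Invent. Math. 211 (2018).
- [KL] M. Khovanov, A. Lauda, *A diagrammatic approach to categorification of quantum groups I, II*, Represent. Theory 13 (2009); Trans. Amer. Math. Soc. 363 (2011).
- [KMR] A. Kleshchev, A. Mathas, A. Ram, *Universal graded Specht modules for cyclotomic Hecke algebras*, Proc. London Math. Soc. 105 (2012).
- [LLT] A. Lascoux, B. Leclerc, J.-Y. Thibon, *Hecke algebras at roots of unity and crystal bases of quantum affine algebras*, Comm. Math. Phys. 181 (1996).
- [Mak1] R. Maksimau, *Canonical basis, KLR algebras and parity sheaves*, J. Algebra 422 (2015).
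- [Mak2] R. Maksimau, *Categorical representations and KLR algebras*, Algebra Number Theory 12 (2018).
- [MNSS] R. Muth, T. Nicewicz, L. Speyer, L. Sutton, *A skew Specht perspective of RoCK blocks and cuspidal systems for KLR algebras in affine type A*, arXiv:2405.15759.
- [MVW] C. Matthews, L. Vaserstein, B. Weisfeiler, *Congruence properties of Zariski-dense subgroups I*, Proc. London Math. Soc. 48 (1984).
- [Ric] M. Richards, *Some decomposition numbers for Hecke algebras of general linear groups*, Math. Proc. Cambridge Philos. Soc. 119 (1996).
- [Spe] L. Speyer, *The minimal counterexample to James's conjecture*, arXiv:2601.08218.
- [SV] A. Salehi Golsefidy, P. Varjú, *Expansion in perfect groups*, Geom. Funct. Anal. 22 (2012).
- [VV] M. Varagnolo, E. Vasserot, *Canonical bases and KLR-algebras*, J. Reine Angew. Math. 659 (2011).
- [Wil1] G. Williamson, *On an analogue of the James conjecture*, Represent. Theory 18 (2014).
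- [Wil2] G. Williamson, *Schubert calculus and torsion explosion*, with an appendix joint with A. Kontorovich and P. McNamara, J. Amer. Math. Soc. 30 (2017).
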